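\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algorithmic}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\Wone}{\mathsf{W[1]}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\comp}{comp}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\Reach}{Reach}

\title{\Large Hardness and Tight Approximation for Minimum $k$-cut\\ in Planar and Minor-free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $k$-cut problem we delete edges of least total weight from a connected graph so that $k$ components remain. The problem has a polynomial-time approximation scheme in planar graphs, but it has been open whether it can be solved exactly in polynomial time there. We prove that it cannot, unless $\FPT=\Wone$. The lower bound holds for simple unweighted planar graphs of maximum degree five, and it persists when an additive error of $n^{1/2-\delta}$ is allowed, for any fixed $\delta>0$. The exponent $1/2$ is the right one: we give a polynomial-time algorithm with additive error $O(\sqrt{k})$ in unweighted graphs that exclude a fixed minor. For arbitrary weights we give a randomized efficient approximation scheme, while the lower bound rules out a fully polynomial one. It also follows, under the same assumption, that $k$-cut is polynomial on a minor-closed class exactly when the class has bounded treewidth.
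\end{abstract}

\section{Introduction}

An instance of the \emph{$k$-cut problem} consists of a connected edge-weighted graph on $n$ vertices and an integer $k$. We must delete edges so that $k$ components remain, paying as little weight as possible. The case $k=2$ is the global minimum cut problem. Throughout this paper, $k$ is part of the input.

Goldschmidt and Hochbaum~\cite{GH94} showed that the problem is NP-hard in general graphs, and polynomial for each fixed $k$. Much faster algorithms are now known~\cite{Tho08,GHLL22,LV26}, but their exponents still grow with $k$, and the problem is $\Wone$-hard with this parameter~\cite{DEFPR03}. It can be approximated within a factor of $2$~\cite{SV95}, and no smaller constant is possible under the Small Set Expansion Hypothesis~\cite{Man18}.

Planar graphs allow better algorithms. Kawarabayashi and Thorup~\cite{KT11} proved that unweighted planar $k$-cut is fixed-parameter tractable in $k$. Bateni, Farhadi and Hajiaghayi~\cite{BFH19} gave a polynomial-time approximation scheme (PTAS) for weighted planar and minor-free graphs, and pointed out that the planar problem is not even known to be NP-hard. To our knowledge, no lower bound has accompanied these algorithms, and it has remained possible that planar $k$-cut is simply in $\mathsf{P}$. Our main result excludes this under the standard assumption of parameterized complexity.

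\begin{theorem}\label{thm:hard}
Unless $\FPT=\Wone$, there is no polynomial-time algorithm for the $k$-cut problem in planar graphs. More strongly, for every fixed $\delta>0$, no polynomial-time algorithm finds a $k$-cut with at most $\OPT+n^{1/2-\delta}$ edges in all simple unweighted planar graphs of maximum degree at most five, unless $\FPT=\Wone$.
\end{theorem}

The proof occupies Sections~\ref{sec:closure} and~\ref{sec:kcut}. It reduces the search for a clique of size $t$ to planar $k$-cut, in time $2^{O(t^2)}$ times a polynomial. Because of this factor the theorem is not an NP-hardness result, and we do not claim one. The value of $k$ produced by the reduction is not bounded by any function of $t$, so there is no conflict with~\cite{KT11}.

\begin{corollary}\label{cor:hard}
Assume $\FPT\ne\Wone$.
\begin{enumerate}[label=(\roman*)]
\item Unweighted planar $k$-cut has no fully polynomial-time approximation scheme (FPTAS), and no polynomial-time approximation with ratio $1+k^{-1/2-\delta}$ for any fixed $\delta>0$.
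\item The $k$-cut problem is solvable in polynomial time on a minor-closed class of graphs if and only if the class has bounded treewidth.
\end{enumerate}
\end{corollary}

In Section~\ref{sec:algo} we match these lower bounds with two algorithms. The first shows that the exponent $1/2$ cannot be improved. We write $w_{\max}$ for the largest edge weight.

\begin{theorem}\label{thm:additive}
For every fixed graph $H$, a deterministic polynomial-time algorithm finds a $k$-cut of weight at most $\OPT+O_H(w_{\max}\sqrt{k})$ in simple $H$-minor-free graphs. In unweighted graphs its approximation ratio is $1+O_H(1/\sqrt{k})$.
\end{theorem}

The scheme of~\cite{BFH19} takes time $n^{O_H(1/\epsilon^3)}$. The second algorithm removes $\epsilon$ from the exponent of $n$. By Corollary~\ref{cor:hard}, no deterministic scheme can in addition have a polynomial dependence on $1/\epsilon$.

\begin{theorem}\label{thm:eptas}
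For every fixed graph $H$ and every $0<\epsilon\le 1/2$, a randomized algorithm finds a $(1+\epsilon)$-approximate $k$-cut in weighted $H$-minor-free graphs, with probability at least $1/2$, in time $2^{O_H(\epsilon^{-2}\log(1/\epsilon))}\,n^{O(1)}$.
\end{theorem}

We now outline the reduction. If the requirement of $k$ components is replaced by a fixed reward per component, the problem becomes a submodular minimization and is easy. So all the difficulty must be carried by the single number $k$, which has only about $\log n$ bits. A parameterized reduction can afford to spend $O(t^2)$ of these bits, and this turns out to be enough.

We first prove hardness of an intermediate problem: in a planar digraph whose vertices have sizes, find a set that no arc leaves and whose total size equals a given target. The sources of our digraph form $O(t^2)$ groups, and one bit of the target per group forces the set to contain exactly one source from each group. The sets reachable from sources in neighboring groups overlap, and the size of the overlap can be made to express a Monge function of the two choices. By presenting a choice to its neighbor twice, once in each order, we obtain arbitrary binary constraints. This suffices to encode a clique.

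We then replace each vertex of the digraph by a long cylindrical grid, oriented so that every vertex has outdegree two. In such a graph a $k$-cut has $2k$ edges, up to a correction that depends only on the parts with more than one vertex. When the correction is small, each cylinder is either almost entirely inside one part or almost entirely broken into single vertices. The cylinders of the first kind form a solution of the intermediate problem.

\subsection{Related Works}

In the multiway cut problem the $k$ vertices to be separated are prescribed. Dahlhaus et al.~\cite{DJPSY94} proved that it is NP-hard in planar graphs when $k$ is part of the input, and it has a PTAS there~\cite{BHKM12}. That hardness proof depends on the terminals, which have no counterpart in $k$-cut.

Our reduction starts from a form of Marx's Grid Tiling problem~\cite{Marx07,CFK15}. The use of parameterized assumptions to exclude polynomial-time algorithms for problems that are not known to be NP-hard has a long history, see~\cite{PY96,CJK02}, and Molter~\cite{Mol26} gives a recent account of running-time lower bounds under $\FPT\ne\Wone$. Our intermediate problem is an exact-sum version of the partially ordered knapsack problem~\cite{JN83}. The representation of a Monge matrix by partial sums of nonnegative numbers is classical~\cite{BKR96}. Simulating vertex weights by large grids is familiar from the work of Papadimitriou and Sideri on bisection~\cite{PS96}, and the link between $k$-cuts and dense subgraphs already underlies the reduction in~\cite{DEFPR03}.

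Our algorithms round the Lagrangian relaxation of Barahona~\cite{Bar00} and of Ravi and Sinha~\cite{RS08}, which is equivalent to the standard linear program for $k$-cut~\cite{CQX20}. The idea of finding a cheap piece by averaging over a separator decomposition is taken from~\cite{BFH19}. We apply it at geometrically decreasing scales. Theorem~\ref{thm:eptas} also calls the parameterized approximation scheme of Lokshtanov, Saurabh and Surianarayanan~\cite{LSS20}.

\section{Preliminaries}

We write $[N]=\{1,\dots,N\}$, and extend functions on elements to sets by summation. An input graph $G=(V,E;w)$ is connected, has $n$ vertices, and has positive rational weights. Polynomial factors in running times include the bit length of the weights. The number of components of a graph is denoted by $\comp(\cdot)$.

For a partition $\cP$ of $V$, let $\partial\cP$ be the set of edges between different parts, and let $w(\cP)=w(\partial\cP)$. A \emph{$k$-cut} is a partition into $k$ nonempty parts, and $\OPT$ is the least weight of a $k$-cut. If $\comp(G-F)\ge k$, then putting edges of $F$ back one at a time yields exactly $k$ components. Hence $\OPT$ is also the least weight of an edge set whose removal leaves exactly $k$, or at least $k$, components.

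The \textsc{Clique} problem asks whether a graph on $n_0$ vertices has a clique of size $t$. If it can be solved in time $f(t)\,n_0^{O(1)}$ for a computable function $f$, then $\FPT=\Wone$~\cite{CFK15}. We use it through the following problem.

\begin{definition}[Grid instance]
A \emph{grid instance} consists of integers $t,N\ge2$ and, for each edge $uv$ of the $t\times t$ grid, a function $\varphi_{uv}\colon[N]^2\to\{0,1\}$. The two ends of each edge are given in a fixed order. A \emph{solution} assigns a value $z_u\in[N]$ to each grid vertex $u$ so that $\varphi_{uv}(z_u,z_v)=0$ for all edges $uv$.
\end{definition}

The next lemma is standard~\cite{Marx07,CFK15}. Its short proof is included in the appendix.

\begin{lemma}\label{lem:grid}
An instance of \textsc{Clique} with $2\le t\le n_0$ can be transformed in polynomial time into an equivalent grid instance with the same $t$ and with $N=n_0^2$.
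\end{lemma}

The remaining facts are needed only for the algorithms. For each graph $H$ there is a constant $\beta_H$ such that every simple $H$-minor-free graph on $s$ vertices has at most $\beta_H s$ edges~\cite{Tho84}. The following is a known consequence of the separator theorem~\cite{AST90,LT80}, and we derive it in the appendix.

\begin{lemma}\label{lem:sep}
For each graph $H$ there is an integer $c_H\ge1$ with the following property. Given an $H$-minor-free graph on $s$ vertices and $r\ge1$, we can find in polynomial time at most $c_H s/\sqrt r$ vertices whose removal leaves components with at most $r$ vertices each.
\end{lemma}

For $\lambda\ge0$, a partition $\cP$ and an edge set $F$, put
\[
f_\lambda(\cP)=w(\cP)-\lambda|\cP|,\qquad f_\lambda(F)=w(F)-\lambda\comp(G-F).
\]
These two functions have the same minimum, since $f_\lambda(\partial\cP)\le f_\lambda(\cP)$ and the components of $G-F$ form a partition of value at most $f_\lambda(F)$. For $\lambda>0$, every part of a minimizing partition induces a connected subgraph. The function on edge sets is submodular, because $n-\comp(G-F)$ is the rank of $E\setminus F$ in the graphic matroid.

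\begin{theorem}[Principal sequence of partitions~\cite{Nar91,Bar00,RS08,CQX20}]\label{thm:psp}
In polynomial time we can compute partitions $\cP_0,\dots,\cP_r$ and rational numbers $0=\lambda_0<\lambda_1<\dots<\lambda_r$ such that $\cP_0=\{V\}$, each $\cP_i$ refines $\cP_{i-1}$, the parts of $\cP_r$ are single vertices, and $\cP_i$ minimizes $f_\lambda$ for all $\lambda_i\le\lambda\le\lambda_{i+1}$. Here $\lambda_{r+1}=\infty$.
\end{theorem}

\begin{theorem}[\cite{LSS20}]\label{thm:lss}
Given any weighted graph, an integer $\ell$ and $\epsilon>0$, a randomized algorithm with running time $(\ell/\epsilon)^{O(\ell)}n^{O(1)}$ returns an $\ell$-cut whose weight is within a factor $1+\epsilon$ of the minimum with probability at least $1/2$.
\end{theorem}

\section{Hardness of Exact Closure in Planar Digraphs}\label{sec:closure}

In this section we encode a grid instance in the intermediate problem described in the introduction.

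\begin{definition}[Exact closure]
An instance of \emph{exact closure} consists of a connected plane digraph $D$ in which each vertex is incident with at most four arcs, a positive integer \emph{size} $a(v)$ for each vertex $v$, and an integer $A$ with $1\le A\le a(V(D))$. A set $X\subseteq V(D)$ is \emph{closed} if no arc leaves it. A \emph{solution} is a closed set $X$ with $a(X)=A$. We call $a(V(D))$ the \emph{total size} of the instance.
\end{definition}

\begin{theorem}\label{thm:closure}
A grid instance can be transformed in polynomial time into an equivalent instance of exact closure with total size at most $2^{6t^2}(tN)^{O(1)}$.
\end{theorem}

We describe the digraph first, and choose the sizes afterwards.

\paragraph{Rooms, walls and doors.}
Take the usual drawing of the $t\times t$ grid. Subdivide each edge $uv$ by a new node, and replace the half that ends at $u$ by two parallel edges drawn side by side. We call the nodes of this plane multigraph \emph{rooms} and its edges \emph{walls}. There is a \emph{variable room} for each grid vertex and a \emph{constraint room} for each grid edge. The number of walls is $m=6t(t-1)$, and each room has between two and eight walls.

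We draw each room as a closed disk, stretched along its edges so that each wall becomes a segment common to the boundaries of its two rooms. Apart from these segments the disks are disjoint. On each wall we place $N$ points, called \emph{doors}.

Each room lists its walls in clockwise order. In a variable room, we start the list so that any two parallel walls are consecutive in it. In the constraint room of $uv$, we start the list so that the wall shared with $v$ comes second. Two walls that are consecutive in the list form a \emph{corner} of the room. The list is linear, so it does not wrap around.

The doors of a wall receive the \emph{labels} $1,\dots,N$ in order along the wall, in one of the two possible directions. A wall is \emph{increasing} in a room if its labels increase clockwise around that room, and \emph{decreasing} otherwise. Thus a wall is increasing in one of its rooms and decreasing in the other. Every wall belongs to exactly one variable room, so we may choose the directions such that increasing and decreasing walls alternate in the list of every variable room.

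In the constraint room of $uv$, the two walls shared with $u$ now have opposite directions. Let $W^0_{uv}$ be the wall shared with $v$. Of the other two, let $W^+_{uv}$ be the one that has the same direction as $W^0_{uv}$ in this room, and let $W^-_{uv}$ be the remaining one.

\paragraph{The digraph.}
All doors are vertices of $D$. Consider a room with $r$ walls, and number its doors $1,\dots,rN$ clockwise, following its list. For all $1\le i<j\le rN$ we create an \emph{interval vertex} $[i,j]$ belonging to this room, and we write $[i,i]$ for its $i$-th door. For all $i\le j$ we add the arcs
\[
[i,j]\to[i-1,j]\quad\text{if } i>1,\qquad\qquad [i,j]\to[i,j+1]\quad\text{if } j<rN.
\]
Placing $[i,j]$ at the point $((i+j)/2,\;j-i)$ draws these arcs as part of a rotated square lattice, with the doors in order along the bottom line. So they can be drawn inside the disk of the room without crossings, and $D$ is a plane digraph. It is connected, because every vertex of a room reaches $[1,rN]$ and adjacent rooms share doors. Each vertex is incident with at most four arcs.

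No arc enters a door. Apart from itself, a door reaches exactly the intervals that contain it in its two rooms. A \emph{selection} $x$ picks one door from every wall, and we write $x_W\in[N]$ for the label picked in wall $W$. Let $\Reach(x)$ be the smallest closed set containing the selected doors.

\paragraph{Costs of corners.}
We give each corner a cost that depends on the two labels selected in it. A corner formed by walls $W$ and $W'$ in a variable room costs
\[
(3N+1)(x_W-x_{W'})^2 .
\]
In the constraint room of $uv$, let $x^+,x^0,x^-$ be the labels selected in $W^+_{uv},W^0_{uv},W^-_{uv}$. The corner formed by $W^+_{uv}$ and $W^0_{uv}$ and the corner formed by $W^-_{uv}$ and $W^0_{uv}$ cost, respectively,
\[
\varphi_{uv}(x^+,x^0)+3x^+x^0\qquad\text{and}\qquad -3x^-x^0 .
\]
Let $\Phi(x)$ be the total cost of all corners.

\begin{lemma}\label{lem:phi}
Every selection has $\Phi(x)\ge0$. Some selection has $\Phi(x)=0$ if and only if the grid instance has a solution.
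\end{lemma}

\begin{proof}
Fix a grid edge $uv$ and put $d=x^+-x^-$. The walls $W^+_{uv}$ and $W^-_{uv}$ form a corner of the room of $u$. This corner and the two corners of the constraint room together cost
\[
\varphi_{uv}(x^+,x^0)+3d\,x^0+(3N+1)d^2\;\ge\;\varphi_{uv}(x^+,x^0)+d^2,
\]
where we used $x^0\le N$ and $|d|\le d^2$. These groups of three corners are disjoint for different grid edges. Every other corner lies in a variable room and has nonnegative cost. Hence $\Phi(x)\ge0$.

If $\Phi(x)=0$, then consecutive walls of each variable room $u$ have the same selected label, so all walls of that room have a common label $z_u$. Moreover, all the terms $\varphi_{uv}(z_u,z_v)$ vanish, so $z$ is a solution. Conversely, given a solution $z$, selecting the label $z_u$ in every wall of the room of $u$ gives $\Phi(x)=0$.
\end{proof}

The directions of the walls were chosen so that $\Phi$ can be measured by the weight of a reachable set.

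\begin{lemma}\label{lem:weights}
In polynomial time we can compute positive integers $b(v)$ for $v\in V(D)$ and a positive integer $B$, all at most $(tN)^{O(1)}$, such that every selection $x$ satisfies
\[
b(\Reach(x))=B+\Phi(x).
\]
\end{lemma}

\begin{proof}
The \emph{mixed differences} of a function $\psi$ on $[N]^2$ are the numbers
\[
\Delta\psi(i,j)=\psi(i+1,j+1)-\psi(i+1,j)-\psi(i,j+1)+\psi(i,j),\qquad i,j\in[N-1].
\]
Reversing the order of one argument negates the collection of mixed differences. Reversing both arguments, or exchanging them, preserves it.

Consider a corner, with wall $W$ preceding wall $W'$ in the list of the room. Let $p,p'\in[N]$ be the clockwise positions of the selected doors within $W$ and $W'$. Thus $p=x_W$ if $W$ is increasing in this room and $p=N+1-x_W$ otherwise, and similarly for $p'$. Let $\psi(p,p')$ be the cost of the corner as a function of the positions. All mixed differences of $\psi$ are at least $1$, as the following three cases show.
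\begin{itemize}
\item In a variable room, the mixed differences in terms of labels equal $-2(3N+1)$, and the two walls have opposite directions.
\item For $W^+_{uv}$ and $W^0_{uv}$, the mixed differences in terms of labels are at least $3-2=1$, and the two walls have the same direction.
\item For $W^-_{uv}$ and $W^0_{uv}$, the mixed differences in terms of labels equal $-3$, and the two walls have opposite directions.
\end{itemize}

For $2\le i\le N$ and $1\le j\le N-1$, give the weight $\Delta\psi(i-1,j)$ to the interval that starts at position $i$ of $W$ and ends at position $j$ of $W'$. This interval lies outside $\Reach(x)$ exactly when $i>p$ and $j<p'$. The total weight of such intervals outside $\Reach(x)$ is therefore
\[
\sum_{i=p+1}^{N}\;\sum_{j=1}^{p'-1}\Delta\psi(i-1,j)=\psi(N,p')-\psi(N,1)-\psi(p,p')+\psi(p,1).
\]
So their total weight inside $\Reach(x)$ is $\psi(p,p')-\psi(p,1)-\psi(N,p')$ plus a constant.

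Do this for every corner, and give weight $1$ to all remaining interval vertices. A remaining interval either contains a whole wall, in which case it always lies in $\Reach(x)$, or is contained in a single wall $W$, in which case its membership depends only on $x_W$. Consequently, the interval vertices in $\Reach(x)$ have total weight
\[
\Phi(x)+\sum_W g_W(x_W)
\]
for integer functions $g_W$, into which we have absorbed the constants. These functions are given explicitly by the above, and their absolute values are at most $(tN)^{O(1)}$.

Let $M$ be one more than the largest of these absolute values. Give the weight $M-g_W(y)\ge1$ to the door with label $y$ in wall $W$. The only doors in $\Reach(x)$ are the selected ones, so $b(\Reach(x))=mM+\Phi(x)$. We take $B=mM$.
\end{proof}

It remains to force a closed set to contain exactly one door of each wall.

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
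Number the walls $0,\dots,m-1$ and put $\Lambda=1+\max\{B,\,b(V(D))\}$. Note that $\Lambda$ exceeds the number of doors. Define
\[
a(v)=\begin{cases} b(v) & \text{if $v$ is an interval vertex,}\\ b(v)+\Lambda+2^i\Lambda^2 & \text{if $v$ is a door of wall $i$,}\end{cases}
\qquad A=B+m\Lambda+(2^m-1)\Lambda^2 .
\]
We have $A\le a(V(D))$, since every wall has at least two doors. The digraph has $O(t^2N^2)$ vertices and $m\le 6t^2$, so the total size is as claimed.

Let $X$ be any vertex set, and let $n_i$ be the number of its doors in wall $i$. Comparing digits in base $\Lambda$, we see that $a(X)=A$ holds if and only if
\[
b(X)=B,\qquad \sum_i n_i=m,\qquad \sum_i n_i2^i=2^m-1 .
\]
The last two equations hold exactly when all $n_i$ equal $1$. Indeed, suppose that they hold and some $n_i\ge2$. By repeatedly merging two equal powers of two, we could write $2^m-1$ as a sum of fewer than $m$ distinct powers of two, which is impossible.

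If the grid instance has a solution, take a selection with $\Phi(x)=0$. By Lemma~\ref{lem:weights}, $\Reach(x)$ is a closed set of size $A$. Conversely, let $X$ be closed with $a(X)=A$. Its doors form a selection $x$, and $X\supseteq\Reach(x)$. Hence
\[
B=b(X)\ge b(\Reach(x))=B+\Phi(x).
\]
By Lemma~\ref{lem:phi}, $\Phi(x)=0$ and the grid instance has a solution.
\end{proof}

\section{Hardness of $k$-cut in Planar Graphs}\label{sec:kcut}

We now turn the target size into a number of components. The reduction has a parameter $\gamma$, which controls the gap between positive and negative instances.

\begin{theorem}\label{thm:gap}
Let $(D,a,A)$ be an instance of exact closure with $q$ vertices and total size $\sigma$, and let $\gamma\ge0$ be an integer. In time polynomial in $\sigma+\gamma$ we can construct an integer $k$ and a connected simple planar graph $G$, of maximum degree at most five and with $n\le64(\gamma+2q)^2\sigma$ vertices, such that the following hold.
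\begin{enumerate}[label=(\alph*)]
\item If the instance has a solution, then $G$ has a $k$-cut with $2(k-1)$ edges.
\item If $G$ has a $k$-cut with at most $2(k-1)+\gamma$ edges, then the instance has a solution.
\end{enumerate}
\end{theorem}

We construct $G$ together with an orientation, which is used only in the analysis. Put
\[
R=\gamma+2q,\qquad c=8(R+1),\qquad U=4Rc .
\]

\paragraph{Cylinders and links.}
For each $v\in V(D)$, let $h_v=4R\,a(v)$. The \emph{cylinder} $B_v$ consists of the vertices $(v,i,j)$ with $i\in[h_v]$ and $j\in\mathbb{Z}_c$, so $|B_v|=Ua(v)$. Fixing $i$ gives a \emph{ring} and fixing $j$ gives a \emph{column}. A column and its vertices are \emph{even} or \emph{odd} according to the parity of $j$. We draw the rings as concentric circles in a small disk around $v$, with ring $1$ outermost.

Divide the columns of $B_v$ into four sectors of $2(R+1)$ consecutive columns. Assign the arcs of $D$ incident with $v$ to distinct sectors, respecting their cyclic order around $v$. For an arc $v\to u$ of $D$, ring $1$ of $B_v$ has $R+1$ odd vertices in the assigned sector, and ring $1$ of $B_u$ has $R+1$ even vertices in the assigned sector. Join the former to the latter by a noncrossing matching drawn along the arc. These $R+1$ edges are directed from $B_v$ to $B_u$ and are called \emph{links}.

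Each vertex $(v,i,j)$ has exactly two outgoing arcs. Its \emph{ring arc} goes to $(v,i,j+1)$. Its \emph{cross arc} is defined as follows.
\begin{itemize}
\item If $j$ is even, it goes to $(v,i+1,j)$ when $i<h_v$, and to $(v,h_v-1,j+1)$ when $i=h_v$.
\item If $j$ is odd, it goes to $(v,i-1,j)$ when $i>1$. When $i=1$, it is the link starting at this vertex if there is one, and otherwise it goes to $(v,2,j+1)$.
\end{itemize}

Let $G$ be the underlying undirected graph. Each cylinder induces a cylindrical grid with one diagonal added to some of its quadrilateral faces, so $G$ is simple and planar. It is connected because $D$ is. A vertex has at most four grid edges, and at most one further edge, which is a diagonal or a link. Finally,
\[
n=U\sigma=32R(R+1)\sigma\le64R^2\sigma .
\]
We set
\[
k=n-UA+1 .
\]

For a vertex set $S$, let $\out(S)$ be the number of arcs leaving $S$. Every edge of a cut leaves exactly one part, namely the part of its tail. So every partition $\cP$ satisfies
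\begin{equation}\label{eq:out}
|\partial\cP|=\sum_{S\in\cP}\out(S).
\end{equation}
A single vertex has $\out(S)=2$. The next lemma describes all sets for which $\out(S)$ is small. Call a ring \emph{full} for $S$ if it is contained in $S$, \emph{empty} if it is disjoint from $S$, and \emph{mixed} otherwise. We say that $S$ \emph{holds} a vertex $v$ of $D$ if $B_v$ has a full ring.

\begin{lemma}\label{lem:rigid}
Let $S\subseteq V(G)$ satisfy $\out(S)\le R$.
\begin{enumerate}[label=(\roman*)]
\item At most $\out(S)$ rings of $G$ are mixed.
\item If $S$ holds $v$, then $B_v$ has no empty ring.
\item If $S$ holds $v$ and $v\to u$ is an arc of $D$, then $S$ holds $u$.
\item If $S$ holds no vertex and $|S|\ge2$, then $\out(S)\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A ring is a directed cycle, so a mixed ring contains a ring arc that leaves $S$.

(ii) Suppose $B_v$ has both a full ring and an empty ring. Either the even columns or the odd columns provide $c/2>R$ disjoint directed paths from the former to the latter. Each path contains an arc leaving $S$, a contradiction.

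(iii) Suppose $S$ does not hold $u$. Since $h_u>R$, part (i) shows that $B_u$ has an empty ring. For each of the $R+1$ links from $B_v$ to $B_u$, start in a full ring of $B_v$, follow the odd column to the tail of the link, cross the link, and follow the even column to the empty ring of $B_u$. These directed paths are disjoint and each leaves $S$, a contradiction.

(iv) No ring is full, so every ring that meets $S$ contributes a ring arc leaving $S$. A cross arc never has both ends in the same ring. Hence, if $S$ lies within one ring, then $\out(S)\ge1+|S|\ge3$.

Otherwise at least two ring arcs leave $S$, and it suffices to find a cross arc that does. Start at any vertex of $S$ and keep following cross arcs. The walk reaches the end of its column and then traverses another column, missing at most one vertex of that column. It thus visits at least $4R-1>R$ rings. By (i), one of them is empty, so some cross arc of the walk leaves $S$.
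\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
(a) Let $X$ be a solution, and put $S=\bigcup_{v\in X}B_v$. Then $|S|=UA$, and $\out(S)=0$ because $X$ is closed. Take $S$ as one part, and make each of the other $n-UA=k-1$ vertices a part by itself. By~\eqref{eq:out}, this $k$-cut has $2(k-1)$ edges.

(b) Let $\cP$ be a $k$-cut with at most $2(k-1)+\gamma$ edges. By~\eqref{eq:out},
\begin{equation}\label{eq:excess}
\sum_{S\in\cP}\bigl(\out(S)-2\bigr)\le\gamma-2 .
\end{equation}
Let $\cP'$ consist of the parts that have $\out(S)\le R$ and hold some vertex of $D$. Let $\cP''$ consist of all other parts with at least two vertices. The remaining parts are single vertices, and they contribute zero to~\eqref{eq:excess}.

Two parts of $\cP'$ cannot hold the same vertex: a ring that is full for one is empty for the other, contrary to Lemma~\ref{lem:rigid}(ii). So $|\cP'|\le q$. Every $S\in\cP''$ has $\out(S)\ge3$, either because $\out(S)>R\ge2$ or by Lemma~\ref{lem:rigid}(iv). Inequality~\eqref{eq:excess} now gives
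\[
\sum_{S\in\cP'}\out(S)+\sum_{S\in\cP''}\bigl(\out(S)-2\bigr)\le\gamma-2+2|\cP'|\le R-2 .
\]
The terms of the first sum are nonnegative and those of the second are at least $1$. It follows that every part has $\out(S)\le R$, so the parts in $\cP''$ hold nothing. It also follows that $|\cP''|\le R$. Writing $\cQ=\cP'\cup\cP''$, we obtain
\begin{equation}\label{eq:few}
|\cQ|\le2R,\qquad \sum_{S\in\cQ}\out(S)\le3R .
\end{equation}

Let $X$ be the set of vertices of $D$ that are held by some part. By Lemma~\ref{lem:rigid}(iii), $X$ is closed. By Lemma~\ref{lem:rigid}(ii), a part $S$ differs from the union of the cylinders it holds only within its mixed rings. These rings contain at most $c\cdot\out(S)$ vertices. Summing over $\cQ$ and using~\eqref{eq:few}, we get
\[
\Bigl|\sum_{S\in\cQ}|S|-Ua(X)\Bigr|\le3Rc .
\]
On the other hand, $\cP$ has exactly $k$ parts, so
\[
\sum_{S\in\cQ}|S|-|\cQ|=n-k=UA-1 .
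\]
Therefore
\[
U\,|A-a(X)|\le3Rc+2R+1<4Rc=U .
\]
Since $A$ and $a(X)$ are integers, they are equal, and $X$ is a solution.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We may assume $0<\delta<1/2$. Given an instance of \textsc{Clique}, apply Lemma~\ref{lem:grid} and Theorem~\ref{thm:closure}. This gives an equivalent instance of exact closure with $q$ vertices and total size $\sigma\le2^{6t^2}n_0^{O(1)}$. Apply Theorem~\ref{thm:gap} with
\[
\gamma=(16\sigma)^{\lceil1/(2\delta)\rceil}.
\]
Since $\gamma\ge16\sigma\ge2q$, we have $n\le256\gamma^2\sigma$, and hence
\[
n^{1/2-\delta}\le16\sigma\,\gamma^{1-2\delta}\le\gamma .
\]
Suppose an algorithm has additive error at most $n^{1/2-\delta}$. By Theorem~\ref{thm:gap}, it returns a $k$-cut of $G$ with at most $2(k-1)+\gamma$ edges if and only if the clique exists. For fixed $\delta$, both $n$ and the time needed to construct $G$ are at most $2^{O(t^2)}n_0^{O(1)}$. If the algorithm runs in polynomial time, we have solved \textsc{Clique} in time $2^{O(t^2)}n_0^{O(1)}$, and so $\FPT=\Wone$.
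\end{proof}

Corollary~\ref{cor:hard} is deduced from this theorem in the appendix.

\section{Matching Algorithms in Minor-free Graphs}\label{sec:algo}

Throughout this section $G$ is $H$-minor-free, $2\le k\le n$, and $C=14c_H$. In the sequence of Theorem~\ref{thm:psp}, choose $i$ with $|\cP_{i-1}|<k\le|\cP_i|$, and put
\[
\cP^-=\cP_{i-1},\qquad\cP^+=\cP_i,\qquad\lambda=\lambda_i,\qquad j=k-|\cP^-|,\qquad L=w(\cP^-)+\lambda j .
\]
Both $\cP^-$ and $\cP^+$ minimize $f_\lambda$. So every edge set $F$ satisfies
\begin{equation}\label{eq:lagr}
w(F)\ge L+\lambda\bigl(\comp(G-F)-k\bigr).
\end{equation}
In particular, $\OPT\ge L\ge\lambda j$.

Our first algorithm refines $\cP^-$ until it has $k$ parts, paying about $\lambda$ for each new part. The following lemma bounds the overhead. An edge \emph{touches} a vertex set if at least one of its ends lies in the set.

\begin{lemma}\label{lem:peel}
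Let $J$ be a weighted $H$-minor-free graph in which every vertex set $S$ induces edges of total weight at most $\lambda|S|$. For any integer $0\le p\le|V(J)|$, we can find in polynomial time a set $Z$ of exactly $p$ vertices such that the edges touching $Z$ have total weight at most $\lambda(p+C\sqrt p)$.
\end{lemma}

\begin{proof}
We use induction on $p$. Suppose first that $\sqrt p<4c_H$. Every nonempty induced subgraph has a vertex of weighted degree at most $2\lambda$. Removing such a vertex $p$ times costs at most $2\lambda p\le\lambda(p+4c_H\sqrt p)$.

Otherwise, let $s=|V(J)|$ and $\theta=2c_H/\sqrt p\le1/2$. By Lemma~\ref{lem:sep}, we can remove at most $\theta s$ vertices so that each remaining component has at most $p/2$ vertices. No edge of $J$ touches two of these components. Together they have at least $(1-\theta)s$ vertices, and they are touched by edges of weight at most $\lambda s$.

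Sort the components by increasing ratio of touching weight to number of vertices. Let $Z_1$ be the union of the longest prefix that has at most $p$ vertices. The ratio of a prefix is at most the overall ratio, so the edges touching $Z_1$ weigh at most
\[
\frac{\lambda|Z_1|}{1-\theta}\le\lambda|Z_1|(1+2\theta)\le\lambda\bigl(|Z_1|+4c_H\sqrt p\bigr).
\]
Moreover, $|Z_1|\ge p/2$. Indeed, either the next component does not fit, or $Z_1$ contains all the components and has at least $s/2$ vertices.

By induction we find $p-|Z_1|\le p/2$ further vertices in $J-Z_1$, and add them to $Z_1$. The total touching weight is at most
\[
\lambda\bigl(p+4c_H\sqrt p+C\sqrt{p/2}\bigr)\le\lambda(p+C\sqrt p),
\]
because $4+14/\sqrt2<14$.
\end{proof}

\begin{algorithm}[t]
\caption{Additive approximation for $k$-cut in minor-free graphs}\label{alg:add}
\begin{algorithmic}[1]
\STATE Compute $\cP^-$, $\cP^+$, $\lambda$ and $j$.
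\STATE Delete $\partial\cP^-$ and contract each part of $\cP^+$. Let $J_1,J_2,\dots$ be the components of the resulting graph, with $s_1,s_2,\dots$ vertices.
\STATE Let $r$ be the least index with $\sum_{l\le r}(s_l-1)\ge j$, and put $p=j-\sum_{l<r}(s_l-1)$.
\STATE Apply Lemma~\ref{lem:peel} to $J_r$ to obtain a set $Z$ of $p$ vertices.
\STATE Starting from $\cP^-$, split each of $J_1,\dots,J_{r-1}$ into its individual vertices, and split each vertex of $Z$ off $J_r$.
\RETURN the corresponding partition of $V$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:round}
Algorithm~\ref{alg:add} returns a $k$-cut of weight at most $L+C\lambda\sqrt j$.
\end{lemma}

\begin{proof}
The parts of $\cP^-$ and $\cP^+$ are connected. So the graphs $J_l$ are minors of $G$, and they correspond to the parts of $\cP^-$. The index $r$ exists because $\sum_l(s_l-1)=|\cP^+|-|\cP^-|\ge j$. Since $p\le s_r-1$, the set $V(J_r)\setminus Z$ is nonempty, and the output has $|\cP^-|+j=k$ parts.

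A nonempty vertex set $S$ of some $J_l$ is a collection of parts of $\cP^+$. Merging these parts cannot decrease $f_\lambda(\cP^+)$, so the edges induced by $S$ weigh at most $\lambda(|S|-1)$. Hence Lemma~\ref{lem:peel} applies to $J_r$, and splitting $J_l$ completely costs at most $\lambda(s_l-1)$. The output therefore weighs at most
\[
w(\cP^-)+\lambda\sum_{l<r}(s_l-1)+\lambda(p+C\sqrt p)\le L+C\lambda\sqrt j. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Since $|\cP^-|<n$, some part $S$ of $\cP^-$ has at least two vertices. Splitting it into single vertices cannot decrease $f_\lambda(\cP^-)$. So the edges inside $S$ weigh at least $\lambda(|S|-1)\ge\lambda|S|/2$. They also weigh at most $\beta_Hw_{\max}|S|$, and thus $\lambda\le2\beta_Hw_{\max}$. By Lemma~\ref{lem:round} and $L\le\OPT$, the additive error is at most $2\beta_HCw_{\max}\sqrt k$. In a connected unweighted graph $\OPT\ge k-1$, which gives the ratio.
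\end{proof}

With arbitrary weights, the error $C\lambda\sqrt j$ may be comparable to $\OPT$. We show that in this case all but $O_H(1/\epsilon^2)$ of the parts can be obtained from an earlier member of the principal sequence. This leads to Algorithm~\ref{alg:eptas}.

\begin{algorithm}[t]
\caption{Efficient approximation scheme for $k$-cut in minor-free graphs}\label{alg:eptas}
\begin{algorithmic}[1]
\IF{$C\lambda\sqrt j\le\epsilon L$}
\RETURN the output of Algorithm~\ref{alg:add}.
\ENDIF
\STATE Put $\mu=\epsilon L/(2C\sqrt j)$, and let $\cQ$ be a member of the principal sequence that minimizes $f_\mu$.
\STATE Form $G'$ from $G-\partial\cQ$ by choosing one vertex in each component and identifying all the chosen vertices.
\STATE Apply Theorem~\ref{thm:lss} to $G'$ with $\ell=k-|\cQ|+1$, and let $F$ be the edge set of the cut found.
\RETURN a $k$-cut obtained by grouping the components of $G-(\partial\cQ\cup F)$.
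\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:eptas}]
If the test in the first line succeeds, Lemma~\ref{lem:round} gives a cut of weight at most $(1+\epsilon)\OPT$. So assume $\epsilon L<C\lambda\sqrt j$. Then $0<\mu<\lambda/2$, and $L\ge\lambda j$ gives $\sqrt j<C/\epsilon$. Adding the inequalities $f_\mu(\cQ)\le f_\mu(\cP^-)$ and $f_\lambda(\cP^-)\le f_\lambda(\cQ)$ shows that $|\cQ|\le|\cP^-|<k$. The comparisons involving $\sqrt j$ can be carried out exactly, by squaring.

Let $F^*$ be an edge set with $w(F^*)=\OPT$ and $\comp(G-F^*)=k$. We first bound $\ell$. From $f_\mu(\cQ)\le f_\mu(F^*)$ and Lemma~\ref{lem:round} we get
\[
\mu(k-|\cQ|)\le\OPT\le L+C\lambda\sqrt j\le(1+C)L .
\]
Hence $k-|\cQ|\le2C(1+C)\sqrt j/\epsilon=O_H(1/\epsilon^2)$. The running time now follows from Theorem~\ref{thm:lss}.

Next we show that little is lost by deleting $\partial\cQ$. Put $F'=F^*\cup\partial\cQ$ and $k'=\comp(G-F')\ge k$. As $\partial\cQ$ minimizes the submodular function $f_\mu$,
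\[
f_\mu(F')\le f_\mu(F^*)+f_\mu(\partial\cQ)-f_\mu(F^*\cap\partial\cQ)\le f_\mu(F^*).
\]
Together with~\eqref{eq:lagr}, this gives
\[
L+\lambda(k'-k)\le w(F')\le\OPT+\mu(k'-k).
\]
Thus $(\lambda-\mu)(k'-k)\le\OPT-L\le C\lambda\sqrt j$. Since $\mu<\lambda/2$, we obtain $k'-k\le2C\sqrt j$, and so
\[
w(F')\le\OPT+2C\mu\sqrt j=\OPT+\epsilon L\le(1+\epsilon)\OPT .
\]

The graph $G-\partial\cQ$ has $|\cQ|$ components. For every edge set $Y$ of $G'$ we therefore have
\[
\comp(G'-Y)=\comp\bigl(G-(\partial\cQ\cup Y)\bigr)-|\cQ|+1 .
\]
Taking $Y=F'\setminus\partial\cQ$ shows that $G'$ has an $\ell$-cut of weight at most $w(F')-w(\cQ)$. Taking $Y=F$ shows that the algorithm obtains at least $k$ components. With probability at least $1/2$, its output weighs at most
\[
w(\cQ)+(1+\epsilon)\bigl(w(F')-w(\cQ)\bigr)\le(1+\epsilon)^2\OPT\le(1+3\epsilon)\OPT .
\]
Running the algorithm with $\epsilon/3$ in place of $\epsilon$ proves the theorem.
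\end{proof}

\appendix
\section{Omitted proofs}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Identify $[N]$ with the set of ordered pairs of vertices of the given graph. A pair $(y,y')$ is \emph{admissible} at the grid vertex $(i,j)$ if either $i=j$ and $y=y'$, or $i\ne j$ and $yy'$ is an edge. Let $\varphi_{uv}$ be zero exactly when both pairs are admissible and they agree in the relevant coordinate. This is the first coordinate if $u$ and $v$ lie in the same row, and the second if they lie in the same column.

A clique $y_1,\dots,y_t$ gives the solution that assigns $(y_i,y_j)$ to $(i,j)$. Conversely, in any solution, row $i$ has a common first coordinate $y_i$ and column $j$ has a common second coordinate $y'_j$. Admissibility on the diagonal gives $y_i=y'_i$. Admissibility off the diagonal then shows that $y_1,\dots,y_t$ are pairwise adjacent.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
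By~\cite{AST90}, there is a constant $c'$ depending on $H$ with the following property. In any $H$-minor-free graph on $x$ vertices, we can find in polynomial time at most $c'\sqrt x$ vertices whose removal leaves components with at most $2x/3$ vertices. Apply this repeatedly to every component with more than $r$ vertices. When a component with $x$ vertices is processed, charge $c'/\sqrt x$ to each of them. The processed components containing a given vertex shrink by a factor of at least $3/2$ each time, and all have more than $r$ vertices. So the vertex is charged at most
\[
\frac{c'}{\sqrt r}\sum_{i\ge0}(2/3)^{i/2}<\frac{6c'}{\sqrt r}
\]
in total, and we may take $c_H=\lceil6c'\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
(i) In an unweighted graph of maximum degree at most five, isolating any $k-1$ vertices shows that $\OPT<5k$. An FPTAS run with $\epsilon=1/(5k)$ would therefore return an optimal cut in polynomial time. For the second statement we may assume $\delta<1/2$. A ratio of $1+k^{-1/2-\delta}$ would give an additive error below $5k^{1/2-\delta}$, which is at most $n^{1/2-\delta/2}$ for all sufficiently large $n$. Smaller graphs can be solved by exhaustive search. Both conclusions contradict Theorem~\ref{thm:hard}.

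(ii) A minor-closed class of unbounded treewidth contains every planar graph~\cite{RS86}, so Theorem~\ref{thm:hard} applies to it. For bounded treewidth we use the usual dynamic program over a tree decomposition~\cite{CFK15}. Consider the edges processed so far that have not been deleted. A state records how their components partition the current bag, and how many of their components no longer meet the bag. The table stores the least deleted weight for each state. There are $O(n)$ states per bag, so the algorithm runs in polynomial time for arbitrary weights.
\end{proof}

\end{document}
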